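\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\bC}{\mathbb C}
\newcommand{\bB}{\mathbb B}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Algebraic Bergman kernels on Stein spaces]{Algebraic Bergman kernels on Stein spaces: classification in dimension two and the type-degree estimate in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the two dimensional normal Stein spaces with smooth pseudoconvex boundary and locally algebraic Bergman kernel. They are the egg domains $\{|z_1|^2+|z_2|^{2p}<1\}$ and their quotients by finite unitary groups acting freely on the boundary. In every dimension, we show that the D'Angelo type of the boundary is at most twice the algebraic degree of the kernel. In particular, a locally rational Bergman kernel forces strong pseudoconvexity.
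\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to find all two dimensional Stein spaces with smooth pseudoconvex boundary whose Bergman kernel is locally algebraic. The second is to extend to all dimensions the known two dimensional bound for the type of the boundary by the algebraic degree of the kernel.

Ebenfelt, Xiao and Xu \cite{EXX1} proved that, among strongly pseudoconvex domains in normal affine surfaces, an algebraic Bergman kernel characterizes the finite ball quotients. There are weakly pseudoconvex examples as well. By a formula of D'Angelo \cite{DA1}, the kernel of the egg domain
\[
E_p=\{|z_1|^2+|z_2|^{2p}<1\},\qquad p=1,2,\dots,
\]
is algebraic of degree $p$. For a smoothly bounded pseudoconvex domain in $\bC^2$ with kernel of degree $d$, it is shown in \cite{EXX2} that the type $r$ of each boundary point satisfies $r\le 2d$. Ebenfelt, Ganguly and Xiao \cite[Theorem 1]{EGX} extended this to two dimensional Stein spaces with finite type boundary. They concluded that such a space is a ball quotient if its kernel is rational in a chart at every boundary point. These works leave open which weakly pseudoconvex domains occur, and their proof of $r\le 2d$ rests on the two dimensional expansion of Hsiao and Savale \cite{HS}.

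Throughout, $\Omega'$ is a normal Stein space of dimension $n\ge2$ with isolated singularities, $\Omega\Subset\Omega'$ is a pseudoconvex domain with smooth boundary, and $K$ is its Bergman kernel form. We say that $K$ is \emph{algebraic of degree $d$} in a chart $(U,z)$, with $U\cap\Omega$ nonempty and connected, if its coefficient $k(z,\bar z)$ has degree $d$ over $\bC(z,\bar z)$. The chart may lie in the interior of $\Omega$. Our hypothesis is that at least one of the following holds:
\begin{enumerate}
\item[(a)] $\partial\Omega$ is of finite D'Angelo 1-type, and $K$ is algebraic in some chart;
\item[(b)] every boundary point lies in a chart in which $K$ is algebraic.
\end{enumerate}
The first main result is the following.

\begin{theorem}\label{T1}
Let $n=2$, and assume {\rm(a)} or {\rm(b)}.
\begin{enumerate}
\item[(i)] There are an integer $p\ge1$ and a finite group $\Gamma\subset U(2)$, preserving $E_p$ and acting freely on $\partial E_p$, such that $\Omega$ is biholomorphic to $E_p/\Gamma$. The map is a diffeomorphism up to the boundary, so the maximal type of $\partial\Omega$ is $2p$.
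\item[(ii)] If $K$ is algebraic of degree $d$ in some chart, then $d\ge p^{|\Gamma|}$.
\end{enumerate}
Conversely, every such quotient satisfies {\rm(a)} and {\rm(b)}, and its kernel has degree exactly $p^{|\Gamma|}$ in the charts inherited from $E_p$.
\end{theorem}

\begin{corollary}\label{C}
A smoothly bounded pseudoconvex domain in $\bC^2$ has algebraic Bergman kernel if and only if it admits an algebraic biholomorphism onto some $E_p$.
\end{corollary}

Some comments are in order. First, Theorem \ref{T1} contains both parts of \cite[Theorem 1]{EGX}, and rationality is now needed in a single chart only. Second, it settles the case of equality: $r=2d$ can hold at a boundary point only if $d=1$ and $\Omega$ is a ball quotient, or $\Omega\cong E_d$. Third, (b) makes no assumption on the type, and it holds for any domain with algebraic kernel in an affine variety. We do not know whether algebraicity in one chart suffices with no further assumption.

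The second main result holds in every dimension.

\begin{theorem}\label{T2}
Let $n\ge2$, and assume {\rm(a)} or {\rm(b)}. If $K$ is algebraic of degree $d$ in some chart, then the D'Angelo 1-type satisfies
\[
\Delta_1(\xi)\le 2d\qquad\text{for every }\xi\in\partial\Omega .
\]
In particular, if $K$ is rational in some chart, then $\partial\Omega$ is strongly pseudoconvex.
\end{theorem}

Equality holds for $\{|z_1|^2+\dots+|z_{n-1}|^2+|z_n|^{2d}<1\}$, by \cite{DA1}. We do not obtain a classification for $n\ge3$, where other examples exist \cite[Section 6]{EXX1}. The question whether a smoothly bounded pseudoconvex domain in $\bC^n$ with rational kernel is biholomorphic to the ball is reduced by Theorem \ref{T2} to the strongly pseudoconvex case, and is not answered here.

The proof of Theorem \ref{T2} keeps from \cite{EXX2} the idea of comparing fractional exponents along a transversal line. In place of an expansion of $K$, it uses an infinite sequence of extremal problems along a complex curve. For Theorem \ref{T1} we map the boundary to the sphere by a branched covering and study a generic branch point. Hsiao, Huang and Li \cite{HHL} made the same reduction for the Cheng--Yau conjecture. The main new step shows that $K$ is transcendental unless the branch curve is a complex line. It is a formal computation in the spirit of Kashiwara's description of the Bergman kernel as a microlocal inverse \cite{Ka}. A Galois argument then excludes all further sheets of the covering.

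Section \ref{S2} constructs suitable boundary charts, and Section \ref{S3} proves Theorem \ref{T2}. Section \ref{S4} analyzes the kernel at a branch point, and Section \ref{S5} proves Theorem \ref{T1}. Two computations are deferred to Appendices \ref{AA} and \ref{AB}.

\section{The Bergman kernel in adapted boundary charts}\label{S2}

Write $M=\partial\Omega$ and $\bN=\{0,1,\dots\}$. The space $\Omega$ is Stein \cite{AN}, so $M$ is connected. Let $A^2$ be the space of square integrable holomorphic $n$-forms, and let $P$ be the Bergman projection. Both can be computed on a resolution of singularities, to which the word ``smooth'' refers. Functions in $\mathcal O(\Omega')$, and forms $\phi_0\,d\phi_1\wedge\dots\wedge d\phi_n$ built from them, realize every finite holomorphic jet at a point of $M$. We use the following known facts.

\begin{enumerate}
\item[(F1)] $k(z,\bar z)\to\infty$ as $z\to M$. For the intersection of $\Omega$ with a small coordinate ball this follows from \cite{OT}. The two kernels are comparable near the center of the ball, by H\"ormander's estimate on the complement in $\Omega$ of a hypersurface containing the singular points.
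\item[(F2)] Let $M$ be of finite type. Then $\psi-P\psi=S\bar\partial\psi$, where $S=\bar\partial^*N$ is continuous on forms that are smooth up to $M$. If $\psi$ is holomorphic in a fixed one-sided neighborhood of $\xi\in M$, then each derivative of $\psi-P\psi$ is bounded near $\xi$ by $C\|\psi\|_{L^2}$. Moreover, $K(z,\bar w)$ is smooth on $\overline\Omega\times\overline\Omega$ off the diagonal of $M\times M$. These are consequences of Catlin's subelliptic estimates \cite{Ca}; see \cite{Be,Bo} and, for manifolds, \cite[Section 2 and Appendix C]{EGX}.
\item[(F3)] A $C^\infty$ function satisfying a nontrivial polynomial equation is real analytic (Malgrange; see \cite[Section 8.1]{BCR}). Thus a smooth hypersurface contained in a proper real algebraic set is real analytic; we call it algebraic. An algebraic holomorphic function on one side of such a hypersurface, smooth up to it, has real analytic boundary values and so extends holomorphically across it.
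\end{enumerate}

\begin{lemma}\label{L21}
Condition {\rm(b)} implies {\rm(a)}.
\end{lemma}

\begin{proof}
As in \cite[Proposition 5.1]{EXX1}, (F1) shows that the leading coefficient of the minimal polynomial of $k$ vanishes on $M$. So $M$ is real analytic by (F3). A neighborhood of $M$ embeds in some $\bC^N$, and a compact real analytic subset of $\bC^N$ contains no complex curve \cite{DF}. Hence $M$ is of finite type \cite{DA2}.
\end{proof}

From now on we assume (a), and $K$ has degree $d$ in $(U,z)$. Let $k(z,\zeta)$, with $\zeta=\bar w$, be the polarized coefficient. Its \emph{reduced degree} $d_0$ is its degree over the field generated by all algebraic functions of $z$ and all algebraic functions of $\zeta$. Clearly $d_0\le d$. The number $d_0$ is unchanged by algebraic changes of coordinates and by analytic continuation.

Fix $\xi\in M$. The forms $K(\cdot,\bar w)$, $w\in U\cap\Omega$, span all holomorphic 1-jets at $\xi$, by the argument of Bell and Ligocka \cite{BL}. Indeed, a functional $\Lambda$ of the 1-jet that kills them kills $K(\cdot,\bar w)$ for all $w$. It therefore kills $P\psi$ for compactly supported $\psi$, and by (F2) for all $\psi$ vanishing to high order on $M$. By Bell's lemma every smooth form has the same projection as such a $\psi$, so $\Lambda=0$.

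We can thus choose $\omega_0,\dots,\omega_n$ in this span, with $\omega_0(\xi)\neq0$, such that
\[
x=(\omega_1/\omega_0,\dots,\omega_n/\omega_0)
\]
is a coordinate system near $\xi$ in $\overline\Omega$ with $x(\xi)=0$. We call it an \emph{adapted chart}. It is smooth up to $M$ and holomorphic inside, so it preserves the type. Note that $x$ is meromorphic on all of $\Omega$.

\begin{lemma}\label{L22}
In an adapted chart, $M$ and $K$ are algebraic. Each $K(\cdot,\bar w)$, $w\in\overline\Omega$, is algebraic and extends holomorphically across $M\setminus\{w\}$. The transition maps between adapted charts are algebraic and extend biholomorphically across $M$. Finally, the polarized coefficient $k(x,y)$ of $K$ satisfies a nontrivial equation
\begin{equation}\label{rel}
\sum_{l=0}^{d_0}c_l(x,y)\,k(x,y)^l=0
\end{equation}
with $c_l$ holomorphic near $(0,0)$.
\end{lemma}

\begin{proof}
On $U\cap\Omega$ the map $x$ is algebraic in $z$ and generically of full rank. So any two adapted charts $x,x'$ are algebraic functions of each other, and $K/(dx\wedge d\bar x')$ is algebraic in $(x,\bar x')$. These polynomial identities persist on all of $\Omega$. To specialize the second variable to $w$, approach $w$ along a generic line and divide the equation by the largest possible power of the parameter. The hypersurface $M$ is algebraic by (F1), and the extension statements follow from (F2) and (F3).

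Continuing from $U$, we get an equation \eqref{rel} near an interior point close to $\xi$, in which each $c_l$ is a finite sum of products $a(x)b(y)$ of algebraic functions. Let $B$ be a small ball at $0$. Let $\mathbb F$ be the field of algebraic functions of $x$ that are meromorphic on $\Omega\cap B$ and extend meromorphically to $0$. Write $c_l=\sum_r e_r(x)c_{lr}$, where the $e_r$ are linearly independent over $\mathbb F$ and the $x$-factors of $c_{lr}$ lie in $\mathbb F$. Since $k(\cdot,y)\in\mathbb F$ for each fixed $y$, we get $\sum_l c_{lr}k^l=0$ for every $r$. One of these equations is nontrivial. Repeat the argument in $y$ and clear denominators.
\end{proof}

The adapted charts glue to a two-sided complex neighborhood of $M$. The phrase ``holomorphic near $M$'' will refer to this neighborhood.

\section{The type-degree estimate: proof of Theorem \ref{T2}}\label{S3}

We work in an adapted chart at $\xi=0$ and identify forms with their coefficients.

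\begin{lemma}\label{L31}
Fix $L$. As $a\to\xi$ in $\Omega$, every $L$-jet at $a$ of size at most $1$ is the jet of an element of $A^2$ of norm $o(1)$.
\end{lemma}

\begin{proof}
If not, duality gives unit functionals on the $L$-jets at points $a_j\to\xi$ that are uniformly bounded on $A^2$. A limit is a nonzero functional $\Lambda$ of the $L$-jet at $\xi$, with $|\Lambda\phi|\le C\|\phi\|$ for all holomorphic $\phi$ smooth up to $M$. Let $\partial^\beta$ be a derivative of highest order occurring in $\Lambda$. Multiplying $\phi$ by a function in $\mathcal O(\Omega')$ with $L$-jet $x^\beta$, we get $|\phi(\xi)|\le C\|\phi\|$.

Let $\mathbf n$ be an inward vector and $\chi$ a fixed cutoff near $\xi$. Let $f_\delta$ be the kernel at the point $\delta\mathbf n$, normalized in $L^2$, and put $\psi=\chi f_\delta(\cdot+\delta\mathbf n)$. Then $\|P\psi\|\le1$, whereas $|P\psi(\xi)|\to\infty$ as $\delta\to0$ by (F1) and (F2). This is a contradiction.
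\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\sigma(s)$ be a holomorphic curve through $0$ of multiplicity $\nu$, along which a defining function of $M$ is $O(|s|^m)$. We must show that $m/\nu\le2d$. We may assume that $\sigma_1$ vanishes to order exactly $\nu$.

\medskip\noindent\textbf{Step 1.}
Take \eqref{rel} to be square-free. Choose an inward transversal vector $\mathbf n$ such that neither the leading coefficient nor the discriminant vanishes identically on the line $(t\mathbf n,t\bar{\mathbf n})$. On this line $k$ is a meromorphic function of $t^{1/e}$ for some $e\le d$. By implicit differentiation, so is every partial derivative of $k$, with the same $e$.

For small $t>0$, let $a_j(f)$ be the coefficient of $s^j$ in $f(t\mathbf n+\sigma(s))$, and set
\[
J_l(t)=\sup\{|a_{l\nu}(f)|^2: f\in A^2,\ \|f\|\le1,\ a_j(f)=0\text{ for }j<l\nu\}.
\]
The linear relations among the $a_j$ do not depend on $t$. The jet $(x_1-t\mathbf n_1)^l$ shows that $J_l>0$. So $J_l$ is a quotient of two Gram determinants, whose entries are fixed linear combinations of derivatives of $k$ at $(t\mathbf n,t\bar{\mathbf n})$. Consequently
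\[
J_l(t)\sim C_l\,t^{-\lambda_l},\qquad C_l>0,\quad \lambda_l\in\tfrac1e\bZ .
\]
For $|s|\le ct^{1/m}$, the point $t\mathbf n+\sigma(s)$ lies in $\Omega$ at distance at least $c't$ from $M$. The mean value and Cauchy inequalities give
\begin{equation}\label{upper}
\lambda_l\le 2n+2l\nu/m .
\end{equation}

\noindent\textbf{Step 2.}
We claim that $\lambda_{l+1}>\lambda_l$. Let $f$ be extremal for $J_l(t)$. It is a combination of derivatives of the kernel, hence smooth up to $M$. Fix $\eta>0$ and a cutoff $\chi$ supported in $|x|<\eta$ and equal to $1$ near $0$. The form $\psi=\chi\cdot(x_1-t\mathbf n_1)f$ has norm at most $2\eta$ for small $t$. By (F2), the $(l+1)\nu$-jet of $\psi-P\psi$ at $t\mathbf n$ is bounded independently of $t$. By Lemma \ref{L31}, for small $t$ there is an element of $A^2$ of norm at most $3\eta$ with the same jet as $\psi$. Hence $J_{l+1}\ge c\eta^{-2}J_l$, where $c>0$ depends only on $\sigma$. Since $\eta$ is arbitrary, $J_{l+1}/J_l\to\infty$, which proves the claim.

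It follows that $\lambda_l\ge\lambda_0+l/e$. Letting $l\to\infty$ in \eqref{upper} gives $m/\nu\le2e\le2d$. For the last assertion, recall that a pseudoconvex point with $\Delta_1=2$ is strongly pseudoconvex.
\end{proof}

\section{The Bergman kernel at a branch point}\label{S4}

In the rest of the paper $n=2$.

\begin{proposition}\label{P41}
There are a finite group $\Gamma\subset\operatorname{Aut}(\bB^2)$, a connected Galois covering $\varpi:\tilde M\to M$ with group $\Gamma$, and a $\Gamma$-equivariant map $F$ to $\bC^2$, holomorphic near $\tilde M$, with the following properties. The map $F$ is algebraic in adapted charts and finite at every point, and $|F|^2-1$ is a defining function of $\tilde M$, negative on the side of $\Omega$.
\end{proposition}

\begin{proof}
Take a strongly pseudoconvex point. Near it $K$ has a Fefferman expansion, by \cite{Fe} and \cite[Theorem 2]{EGX}. Since $K$ is algebraic, the logarithmic coefficient vanishes to infinite order \cite[Section 5]{EXX1}. In dimension two this implies that $M$ is spherical there \cite{Gr,BdM}. So there is a biholomorphic germ $F$ taking $M$ to $\partial\bB^2$, and it is algebraic \cite{We}.

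By Shafikov's theorem \cite[Theorem 1.1]{Sh}, a holomorphic germ from a connected, essentially finite, real analytic hypersurface in $\bC^n$ to the unit sphere of $\bC^n$ continues along every path in the hypersurface; see also \cite{MZ}. Finite type hypersurfaces in $\bC^2$ are essentially finite, so $F$ continues along every path in $M$. By the Poincar\'e--Alexander theorem, its continuations around loops are the germs $\gamma\circ F$, with $\gamma$ in a subgroup $\Gamma\subset\operatorname{Aut}(\bB^2)$. The components of $F$ satisfy polynomial equations over $\bC(x)$, and $x$ is a single-valued meromorphic map near $M$. Hence $\Gamma$ is finite. Let $\tilde M$ be the covering on which $F$ is single-valued.

Near each point, the side of $\Omega$ is filled by small analytic discs attached to $M$ \cite{Tr}. So $|F|<1$ there, and $|F|^2-1$ is a defining function by the Hopf lemma. The fiber of $F$ through a point of $\tilde M$ lies in $\tilde M$, which contains no complex curve. So $F$ is finite.
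\end{proof}

Given a point of $\tilde M$, use a projective transformation to write the ball as $\{t+\bar t>|u|^2\}$, with the point mapped to $0$. Write $F=(t,u)$. Then $dt\ne0$, so $t$ is one of two local coordinates $(t,w)$, and the critical curve is $R=\{u_w=0\}$.

Suppose that the point lies on $R$. Since $F$ is finite, $t$ is nonconstant on each branch of $R$. On $R$ we have $du=u_t\,dt$, so $u=O(t)$. Hence $t+\bar t-|u|^2$ changes sign on each branch, and $R\cap\tilde M$ has infinitely many points nearby. At all but finitely many of them, $R$ is smooth, $F|_R$ is an immersion, and the Jacobian has locally constant order $p-1\ge1$ along $R$. We call these \emph{simple branch points}.

Recenter at a simple branch point $\tilde\xi$. Then $dt|_R\neq0$, so we can choose $w$ with
\begin{equation}\label{nf}
u=\varphi(t)+w^p,\qquad \varphi(0)=\varphi'(0)=0 .
\end{equation}
Here $\varphi'(0)=0$ is arranged by an automorphism of the ball. The function $\varphi$ and the coordinates $(t,w)$ are algebraic. The simple branch points near $\tilde\xi$ form a real arc. Put
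\[
\xi=\varpi(\tilde\xi),\qquad \kappa=1/p,\qquad h=w^p=u-\varphi(t),\qquad K(\cdot,\bar\xi)=f\,dt\wedge dw .
\]

The function $f$ is algebraic. So its Taylor coefficients in $w$ are algebraic functions of $t$. They lie in one finite extension of $\bC(t)$, because the Taylor series has only finitely many conjugates. Their Puiseux expansions give
\[
f\in\bC((t^{1/e}))[[w]]
\]
for some multiple $e$ of $2p$. Let $f^\circ$ be the average of $f$ over multiplication of $w$ by the $p$-th roots of unity. It is a series in monomials $h^jt^\beta$, $j\in\bN$. Let $f^\sharp$ be the sum of its terms with $\beta\in-\kappa+\bZ$. Both series are linear combinations of conjugates of $f$, hence algebraic.

\begin{proposition}\label{P42}
At every simple branch point, $\varphi''(0)=0$. If $\varphi\equiv0$, then $f^\sharp$ is a finite sum and contains a nonzero term with $j=0$.
\end{proposition}

\begin{proof}
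The letter $c$ denotes various constants. We write $x!$ for Euler's factorial function, so that $1/x!=0$ exactly at the negative integers.

\medskip\noindent\textbf{Step 1: The kernel is singular.}
The function $f$ is semialgebraic and continuous on $\overline\Omega\setminus\{\xi\}$ near $\xi$. By the \L ojasiewicz inequality, $f=O(|t|^{-c})$. For small $t>0$ the disc $|h|\le\sqrt t$ lies in the domain. So Cauchy's estimates show that the terms $h^jt^\beta$ of $f^\circ$ satisfy
\begin{equation}\label{wt}
2\beta+j\ge-c .
\end{equation}

For $\psi$ supported in the chart, let $\cD(\psi)$ be the coefficient of $P(\psi\,dt\wedge dw)$ at $\xi$. By (F2), $\cD$ is continuous in some $C^L$ norm. After multiplying $f$ by a constant,
\begin{equation}\label{rep}
\cD(\psi)=\int_\Omega\psi\bar f\,dV
\end{equation}
if $\psi$ vanishes near $\xi$. By approximation, the same holds if $\psi$ vanishes to high order at $\xi$. Fix a cutoff $\chi=\chi(|t|)$. If $\phi$ is holomorphic and sufficiently smooth up to $M$, then
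\begin{equation}\label{cut}
\cD(\chi\phi)=\phi(\xi)-S(\phi\,\bar\partial\chi\wedge dt\wedge dw)(\xi).
\end{equation}

Let $H$ be the group of rotations of $w$ that preserve $\rho=t+\bar t-|u|^2$. It contains the $p$-th roots of unity, and it is the whole circle if $\varphi\equiv0$. We claim that the average $f^H$ does not extend holomorphically to $\xi$.

Suppose it does. Since $\rho_t\ne0$, every $H$-invariant $\psi$ can be written as $\partial_t(\rho\psi')+\psi''$, with $\psi''$ invariant and vanishing to high order on $M$. The first summand is orthogonal to holomorphic functions. So \eqref{rep}, applied to $\psi''$, gives $\cD(\psi)=\int\psi\overline{f^H}$. Take $\psi=\chi/(1+st)$ and let $s\to+\infty$. The integral tends to $0$, while $\cD(\psi)\to1$ by \eqref{cut}. This proves the claim.

\medskip\noindent\textbf{Step 2: The reproducing property in dual variables.}
Expand the powers of $h=u(1-\varphi/u)$ by the binomial series, and write
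\[
g=h^{\kappa-1}f^\circ=\sum g_{a\beta}u^at^\beta,\qquad a\in\kappa+\bZ .
\]
Define $g^\sharp$ from $f^\sharp$ in the same way. Introduce variables $\tau,v$, and put $h_*=v-\bar\varphi(\tau)$, where $\bar\varphi(\tau)=\overline{\varphi(\bar\tau)}$. Powers of $h_*$ are also expanded binomially. For $N\in\bN$, define a formal Radon transform termwise by
\begin{equation}\label{T}
T_N(u^at^\beta)=\frac{a!}{(-\beta-1)!\,m!}\,v^{-a-1}\tau^m,\qquad m=a+\beta+2-N .
\end{equation}
Give $t,\tau$ weight $2$ and $u,v$ weight $1$. By \eqref{wt}, the weights in all these series are bounded below. In each weight, the exponents of $u$ are bounded below and those of $v$ are bounded above. So the products that follow are well defined.

For $i\in\bN$ and $\re s$ large, set
\begin{equation}\label{Z}
Z_i(s)=\int_{t+\bar t>|u|^2}\chi\, f^\circ\,\bar h^{\,i}\,|h|^{2\kappa-2}\,\bar t^{\,s}\,dV(t,u).
\end{equation}
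By \eqref{rep}, $Z_i(s)$ is a constant multiple of $\overline{\cD(\chi h^it^{\bar s})}$. Since $t\neq0$ on the support of $\bar\partial\chi$, formula \eqref{cut} shows that $Z_i$ extends to an entire function. Lemma \ref{LA} computes the residues of $Z_i$, and their vanishing says that $h_*^{i+\kappa-1}T_0g$ has no term in $v^{-1}$. Each power $v^i$ is a combination of $1,h_*,\dots,h_*^i$ with coefficients in $\bC[[\tau]]$. Therefore
\begin{equation}\label{V}
V:=h_*^{\kappa-1}\,T_0g\quad\text{contains no negative power of }v .
\end{equation}

Consider the terms of $f^\circ$ with $\beta$ in a fixed class modulo $\bZ$ other than that of $-\kappa$. Discard those with $\beta\in\bN$, which $T_0$ kills. If any terms remain, their contribution of lowest weight to $g$ is a nonzero sum of monomials $u^{j+\kappa-1}t^\beta$ with $j\ge0$. The factor in \eqref{T} is nonzero for these monomials, so they produce powers $v^{-j-1}$ in $V$. This contradicts \eqref{V}.

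Thus $f^\circ-f^\sharp$ is a power series in $(t,h)$. It converges, because it is algebraic. By Step 1, $f^\sharp\ne0$, and if $\varphi\equiv0$ then $f^\sharp$ has a term with $j=0$. For the terms of $g^\sharp$ the number $m$ is an integer, and $T_N$ kills exactly those with $m<0$. So \eqref{V} gives
\begin{equation}\label{T0}
T_0g^\sharp\in h_*^{1-\kappa}\,\bC[[\tau,v]] .
\end{equation}

If $\varphi\equiv0$, then $V$ contains only negative powers of $v$, so $T_0g^\sharp=0$. Hence $j+\beta$ is bounded above on the terms of $f^\sharp$. Together with $j\ge0$ and \eqref{wt}, this leaves finitely many terms. The second assertion is proved.

\medskip\noindent\textbf{Step 3: A transcendental part.}
Suppose that $b=\bar\varphi''(0)/2\ne0$. The terms $u^at^\beta$ of $g^\sharp$ satisfy
\begin{equation}\label{cone}
\beta+2a\ge-c,\qquad \beta-a\ge-c .
\end{equation}
The first bound follows from $j\ge0$, \eqref{wt} and $\varphi=O(t^2)$. For terms with $a+\beta\le-3$, the second follows from $\beta-a=2(2\beta+a)-3(a+\beta)$. For the other terms it follows from \eqref{T0}, since $\beta-a$ is the degree of $T_0(u^at^\beta)$ when $\deg\tau=1$ and $\deg v=2$.

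Since $\varphi$ is algebraic, there is a nonzero homogeneous polynomial $D$, of degree $N\geq1$ say, with
\begin{equation}\label{D}
D\bigl(\bar\varphi'(\tau),\,\bar\varphi(\tau)-\tau\bar\varphi'(\tau),\,1\bigr)\equiv0 .
\end{equation}
Put $g_1=D(1,t,u)g^\sharp$. It is nonzero and algebraic, and it satisfies \eqref{cone}. Substitute $t=XY$ and $u=Y^2/X$, so that $u^at^\beta=X^{\beta-a}Y^{\beta+2a}$. Then $g_1$ is a monomial times an algebraic formal power series in $X,Y$. By Puiseux's theorem, the coefficient of each power of $X$ is algebraic in $Y$. In other words,
\begin{equation}\label{alg}
\text{the part of $g_1$ with any fixed value of $\beta-a$ is algebraic.}
\end{equation}

In homogeneous coordinates $z=(1,t,u)$ and $\zeta=(1,\tau,v)$, the transforms \eqref{T} read
\[
z_0^{-m-1}z_1^\beta z_2^a\longmapsto\frac{a!}{(-\beta-1)!\,m!}\,\zeta_0^{-\beta-1}\zeta_1^m\zeta_2^{-a-1}.
\]
Multiplication by $z_0,z_1,z_2$ becomes $\partial_{\zeta_1},\partial_{\zeta_0},-\partial_{\zeta_2}$, respectively. Thus $T_Ng_1$ is obtained from $T_0g^\sharp$ by a differential operator of order $N$. By \eqref{D}, its symbol vanishes on the differential of $\zeta_2-\zeta_0\bar\varphi(\zeta_1/\zeta_0)$. So \eqref{T0} gives
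\[
T_Ng_1\in h_*^{\mu}\,\bC[[\tau,v]],\qquad\mu=2-\kappa-N .
\]

We claim that $T_Ng_1=0$. Otherwise its lowest part for $\deg\tau=1$, $\deg v=2$ is
\[
\sum_{j=0}^{J}c_j(v-b\tau^2)^{\mu+j}\tau^{\ell-2j},\qquad \ell\in\bN,\quad J=\lfloor\ell/2\rfloor,
\]
with the $c_j$ not all zero. For $k\in\bN$, its coefficient of $v^{\mu-k}\tau^{\ell+2k}$ is $\sum_jc_j\binom{\mu+j}{k+j}(-b)^{k+j}$. This term is the transform of the term of $g_1$ with
\[
a=k-\mu-1,\qquad\beta=k+\ell+1-\kappa .
\]
Apply the reflection formula to $a!\,(\mu-k)!$ and to $(-\beta-1)!$, and the duplication formula to $(\ell+2k)!$. We find
\[
(g_1)_{a\beta}=C(-b)^k\,\frac{(\ell+2k)!}{\beta!}\sum_{j=0}^J\frac{c_j(-b)^j(\mu+j)!}{(k+j)!}
=(-4b)^k\,Q(k)\,\frac{(k+A)!}{(k+A+J+\frac32-\kappa)!}.
\]
Here $C\ne0$, $A=\ell-J-\frac12$, and $Q$ is a nonzero polynomial of degree at most $J$. These terms share one value of $\beta-a$, and by \eqref{cone} only finitely many other terms have that value. By Lemma \ref{LB} with $y=-4btu$, their sum is not algebraic. This contradicts \eqref{alg} and proves the claim.

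The claim says that $a+\beta\le N-3$ for all terms of $g_1$. On the other hand, $g_1$ is $h^{\kappa-1}$ times a nonzero series in the $h^jt^\beta$, with $j\ge0$ and \eqref{wt}. So its lowest part for $\deg t=1$, $\deg u=2$ is $(u-\bar bt^2)^{\kappa-1}$ times a nonzero finite sum of monomials. As $\kappa\notin\bZ$, this part contains infinitely many powers of $t^2/u$, and $a+\beta$ is unbounded on it. This contradiction shows that $b=0$.
\end{proof}

\section{The classification: proof of Theorem \ref{T1}}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
If $F$ has no critical point on $\tilde M$, it is a covering of $\partial\bB^2$, hence an isomorphism. We then put $p=1$ and go to Step 3.

Otherwise there is an arc of simple branch points. By Proposition \ref{P42}, its image consists of inflection points of the curve $u=\varphi(t)$. So this curve is a line, which we may take to be $\{z_2=0\}$ in the ball. Choose $\tilde\xi$ on the arc such that every element of $\Gamma$ fixing $F(\tilde\xi)$ fixes the line pointwise. This excludes only finitely many points. After a rotation, $F(\tilde\xi)=(1,0)$, and \eqref{nf} holds with $\varphi\equiv0$ for
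\[
t=\frac{1-z_1}{1+z_1},\qquad u=\frac{\sqrt2\,z_2}{1+z_1}.
\]
We regard $z_1,z_2,t,u$ as functions near $\tilde M$ by means of $F$.

\medskip\noindent\textbf{Step 1: A global radical.}
Let $\tilde M^*=\tilde M\setminus\varpi^{-1}(\xi)$, which is connected. Write the pullback of $K(\cdot,\bar\xi)$ as $G\,dt\wedge du$. By Lemma \ref{L22}, $G$ is meromorphic near $\tilde M^*$ and algebraic over $\bC(t,u)$. Expansion at $\tilde\xi$ embeds the field $\mathbb E=\bC(t,u,G)$ in $\bC((t^{1/e}))((w))$, with $G=\kappa w^{1-p}f$.

Put $\theta=wt^{-\kappa}$, so that $\theta^p=u/t$. Average $G/\theta$ over multiplication of $w$ and $t^{1/e}$ by $p$-th and $e$-th roots of unity, respectively. The result is
\[
q=\kappa\,u^{-1}t^{\kappa}f^\sharp .
\]
By Proposition \ref{P42}, $q$ is a Laurent polynomial in $(t,u)$ that contains a monomial $u^{-1}t^k$.

Let $\tr$ denote the average of all conjugates over $\bC(t,u)$. Since $q\in\bC(t,u)$ is an average of conjugates of $G/\theta$, we have $q=\tr(G/\theta)$. If $\theta\notin\mathbb E$, then $\mathbb E(\theta)$ is a nontrivial Kummer extension of $\mathbb E$ in which $G/\theta$ has trace zero. This would give $q=0$. Hence $\theta\in\mathbb E$, so $u/t$ has a single-valued meromorphic $p$-th root near $\tilde M^*$.

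\medskip\noindent\textbf{Step 2: There are no other sheets.}
We claim that $\tilde\xi$ is the only point of $\tilde M$ that $F$ maps to $(1,0)$. At any such point, $t$ vanishes simply, and $u\not\equiv0$ on $\{t=0\}$ because $F$ is finite. So $u/t$ has a simple pole and is not a $p$-th power. By Step 1 the point lies in $\varpi^{-1}(\xi)$. Hence it is $\gamma\tilde\xi$ for some $\gamma\in\Gamma$ fixing $(1,0)$.

By the choice of $\tilde\xi$, we have $\gamma^*t=t$ and $\gamma^*u=\epsilon u$ for a constant $\epsilon$. The form $G\,dt\wedge du$ is $\Gamma$-invariant, so $\gamma^*G=\epsilon^{-1}G$. Also $\gamma^*\theta=\epsilon'\theta$ with $(\epsilon')^p=\epsilon$. Since $\gamma^*$ commutes with $\tr$,
\[
q(t,\epsilon u)=(\epsilon\epsilon')^{-1}q(t,u).
\]
The monomial $u^{-1}t^k$ forces $\epsilon'=1$. So $\gamma$ is the identity, and the claim follows.

The function $(1-z_1)^{\kappa}$ is holomorphic near $\partial\bB^2\setminus\{(1,0)\}$. So a constant multiple $W$ of $\theta\,(1-z_1)^\kappa$ satisfies $W^p=z_2$, and it is holomorphic near $\tilde M^*$. The same argument, applied to a second point of the arc not lying over $\xi$, gives holomorphic $p$-th roots of $z_2$ near the points of $\varpi^{-1}(\xi)$. Hence $W$ extends holomorphically to these points.

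The map $(z_1,W)$ is finite, and the preimage of $\partial E_p$ is $\tilde M$. It is therefore a branched covering between neighborhoods of $\tilde M$ and $\partial E_p$. Its fiber over $(1,0)$ is the single point $\tilde\xi$, where it is biholomorphic. So it has degree one, and $\tilde M\cong\partial E_p$.

\medskip\noindent\textbf{Step 3: Filling in.}
The group $\Gamma$ now acts freely on $\partial E_p$. By Hartogs' theorem it acts on $E_p$. Every finite subgroup of $\operatorname{Aut}(E_p)$ is conjugate to a unitary group, which is diagonal if $p\ge2$. So $M\cong\partial E_p/\Gamma$ with $\Gamma\subset U(2)$, and the isomorphism extends to one-sided neighborhoods. Hartogs' theorem on normal Stein spaces then identifies $\mathcal O(\Omega)$ with $\mathcal O(E_p/\Gamma)$. Thus the isomorphism extends to a biholomorphism $\Omega\to E_p/\Gamma$. By construction it is algebraic in adapted charts. This proves (i).

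\medskip\noindent\textbf{Step 4: The degree.}
By \cite{DA1}, the polarized kernel of $E_p$ is
\[
k_p(X,Y)=\frac1{\pi^2p}\left(\frac{(p-1)R^{1-2p}}{(R-Y)^2}+\frac{2R^{2-2p}}{(R-Y)^3}\right),\qquad R=(1-X)^{1/p},
\]
where $X=z_1\zeta_1$ and $Y=z_2\zeta_2$. The kernel of $E_p/\Gamma$ pulls back to the sum of the translates of this form under $\Gamma$ \cite[Section 3]{EXX1}. For $p=1$ the sum is rational. For $p\ge2$ it is
\[
\sum_{\gamma\in\Gamma}\gamma_1\gamma_2\,k_p(\gamma_1X,\gamma_2Y),\qquad\gamma=\operatorname{diag}(\gamma_1,\gamma_2).
\]
The $\gamma_1$ are distinct, because $\Gamma$ acts freely on $\partial E_p$. The divisors $\gamma_1z_1\zeta_1=1$ are therefore distinct, and they are unramified in the field generated by algebraic functions of $z$ and of $\zeta$. Over that field, the radicals $R_\gamma=(1-\gamma_1X)^{1/p}$ generate an extension with group $(\bZ/p)^{|\Gamma|}$. The sum has a pole on $R_\gamma=\gamma_2Y$ and on none of the conjugates of this divisor. So no nontrivial element of the group fixes it.

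Hence the reduced degree is $p^{|\Gamma|}$, and so is the degree in the charts inherited from $E_p$. This proves the converse statement. Since $d\ge d_0$, it also proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
A domain with algebraic kernel satisfies (b). If $\Gamma$ is nontrivial, then $E_p/\Gamma$ is singular at the origin, so $\Gamma$ is trivial here. The map in Step 3 is algebraic in adapted charts, and these are algebraic in the coordinates of $\bC^2$. The converse follows from the transformation law for the Bergman kernel.
\end{proof}

\appendix

\section{The residues of $Z_i$}\label{AA}

We use the notation of Section \ref{S4}, and regard $f^\circ$ as a function of $(t,u)$.

\begin{lemma}\label{LA}
The integral \eqref{Z} extends meromorphically in $s$. Its residue at $s_0$ is $\pi^2$ times the coefficient of $v^{-1}\tau^{-1}$ in $\tau^{s_0}h_*^{i+\kappa-1}T_0g$.
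\end{lemma}

\begin{proof}
\textbf{Step 1: Reduction to monomials.}
By \eqref{wt}, $t^cf^\circ$ is a formal power series in $t^{1/e}$ and $ht^{-1/2}$, for a suitable integer $c$. It is algebraic, hence convergent. It therefore represents $f^\circ$ on the connected set $\{|u|^2<2\re t,\ |u|<2|t|\}$ near $0$. Remove from $f^\circ$ the finitely many terms with $j+\beta\le L$, and call the remainder $f_L$. Then $f_L=O(|t|^L)$ on this set. The terms of $f_L$ contribute to the asserted residues only at points $s_0<-L$.

Put $r^2=2\re t$, and consider the integral over a slice,
\[
I(t)=\int_{|u|<r}f_L\,\bar h^{\,i}|h|^{2\kappa-2}\,dA(u).
\]
If $r\le2|t|$, then $I(t)=O(|t|^L)$. If $r>2|t|$, Stokes' theorem shows that $I(t)$ is a constant multiple of
\[
\oint_{|u|=r}f_L\,\bar h^{\,i+1}|h|^{2\kappa-2}\,du .
\]
On this circle,
\[
\bar h=\frac{r^2}u-\overline{\varphi(t)},\qquad |h|^2=r^2\Bigl(1-\frac{\varphi(t)}u\Bigr)\Bigl(1-\frac{u\,\overline{\varphi(t)}}{r^2}\Bigr).
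\]
These expressions are holomorphic in the annulus $2|t|\le|u|\le r$, and the last two factors are $1+O(|t|)$ there. Move the contour to $|u|=2|t|$. On it the first expression is bounded, and $r^{2\kappa-2}\le|t|^{-2}$. So $I(t)=O(|t|^{L-1})$ in both cases, and the contribution of $f_L$ to $Z_i$ is holomorphic for $\re s>-L$. Since $L$ is arbitrary, it suffices to treat $f^\circ=h^jt^\beta$.

\medskip\noindent\textbf{Step 2: A monomial.}
Let $\kappa$ now vary in the half-plane $\re\kappa>0$, with $\beta$ fixed. Put
\[
t'=t-\re\bigl(h\,\overline{\varphi(t)}\bigr)-\tfrac12|\varphi(t)|^2 .
\]
In the real analytic coordinates $(t',h)$ the domain is $\{2\re t'>|h|^2\}$, and $t-t'$ lies in the ideal $(t',\bar t')^2$. Substitute $t'=\varepsilon^2e^{\sqrt{-1}\vartheta}$ and $h=\varepsilon\eta$, and integrate in $\vartheta$ and $\eta$. The integral becomes
\[
\int_0^\infty\varepsilon^{2(s+\kappa+\beta)+i+j+3}\,B(\varepsilon,\kappa,s)\,d\varepsilon ,
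\]
where $B$ is smooth with compact support in $\varepsilon\ge0$ and holomorphic in $(\kappa,s)$. So it extends meromorphically in $s$, with simple poles at $2(s+\kappa+\beta)+i+j+4=-l$, $l\in\bN$. For each $l$ the residue is holomorphic in $\kappa$. The asserted value is meromorphic in $\kappa$ and regular at $1/p$. It is therefore enough to compare the two for fixed $l$ and large real $\kappa$.

For large $\kappa$, the function $h^j\bar h^i|h|^{2\kappa-2}$ has as many derivatives as we wish. Apply Taylor's formula in $\varphi$, and then expand $\varphi$ in $t$. The factor $\varphi/u$ has weight at least $3$, so the remainder can be made to have no effect on the $l$-th pole. What is left is a finite sum of terms $u^a\bar u^{a'}t^{\beta'}\bar t^{\,s'}$, with $a,a'\in\kappa+\bZ$ and $s'\in s+\bN$, whose coefficients are those of the binomial series. Such a term integrates to zero unless $a=a'$. In that case it gives
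\[
\frac{\pi}{a+1}\int_{\re t>0}\chi\,(t+\bar t)^{a+1}\,t^{\beta'}\,\bar t^{\,s'}\,dA(t).
\]
In polar coordinates this has a single pole, at $s'=-m-1$, where $m=a+\beta'+2$. By Cauchy's beta integral, the residue is
\[
\frac\pi{a+1}\int_{-\pi/2}^{\pi/2}(2\cos\vartheta)^{a+1}e^{\sqrt{-1}(\beta'+m+1)\vartheta}\,d\vartheta=\pi^2\,\frac{a!}{(-\beta'-1)!\,m!}.
\]
This is $\pi^2$ times the coefficient of $v^{-1}\tau^{-1}$ in $v^{a}\tau^{s'}T_0(u^at^{\beta'})$, as required.
\end{proof}

\section{A transcendence lemma}\label{AB}

\begin{lemma}\label{LB}
Let $0<\kappa<1$, $A\in-\frac12+\bN$ and $J\in\bN$. Let $Q$ be a nonzero polynomial of degree at most $J$. Then the series
\[
\sum_{k\ge0}Q(k)\,\frac{(k+A)!}{(k+A+J+\frac32-\kappa)!}\,y^k
\]
is not algebraic.
\end{lemma}

\begin{proof}
For $0\le i\le J$, the beta integral $\int_0^1x^{k+A+i}(1-x)^{1/2-\kappa}dx$ has the form of the above coefficient, with a polynomial of degree $J$ in place of $Q$. These $J+1$ sequences are linearly independent, so they span all sequences of that form. Thus the coefficient of $y^k$ is $\int_0^1x^k\omega(x)\,dx$, where
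\[
\omega(x)=x^A(1-x)^{1/2-\kappa}q(x)
\]
and $q$ is a nonzero polynomial.

If the series is algebraic, then so is $\Phi(z)=\int_0^1\omega(x)(z-x)^{-1}dx$. The function $\Phi$ continues along all paths in $\bC\setminus\{0,1\}$, and its jump across $(0,1)$ is a nonzero multiple of $\omega$. So the monodromy group acts by affine maps on the line of germs $\Phi+\bC\omega$. The orbit of $\Phi$ is finite, and its centroid $\Phi+c\,\omega$ is a fixed point. A large loop fixes $\Phi$ and multiplies $\omega$ by $e^{-2\pi\sqrt{-1}\kappa}\neq1$. Hence $c=0$, and $\Phi$ is single-valued. This contradicts the nonzero jump.
\end{proof}

\end{document}
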